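\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Ker}{Ker}

\title{Category $\OO$ for rational Cherednik algebras\\
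as a category of coherent sheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that for any finite group $W\subset U(\h)$ and any Hermitian
parameter $c$, category $\OO$ of the rational Cherednik algebra is
equivalent to a full subcategory of graded $W$-equivariant coherent sheaves
on $\h\oplus\h^*$. This subcategory is defined by two inequalities on Koszul
homology, and $c$ enters only through these inequalities. The equivalence
preserves characters, supports and all Ext groups. An irreducible
representation is unitary exactly when its sheaf lives on the zero section.

We also show that, for every such $c$, the whole equivariant derived category
of sheaves supported on $\h$ has a semiorthogonal decomposition into copies
of the derived category $\OO$.
\end{abstract}

\section{Introduction}

A basic problem about a quantized algebra is to decide how much of its
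representation theory is visible in the classical limit. The rational
Cherednik algebra $H_c(W,\h)$ deforms the algebra
$R=\CC W\ltimes S(\h\oplus\h^*)$, whose finitely generated modules are the
$W$-equivariant coherent sheaves on $T^*\h$. A representation with a good
filtration therefore gives a sheaf. But the sheaf depends on the filtration,
and this construction in general preserves neither morphisms nor extensions.

The unitary representations, whose study was begun by Etingof and Stoica
\cite{ES}, suggest that one can do better. Their positive definite form leads
to a Hodge theory for the Koszul complex \cite{HW}, and their classical limit
is just the underlying $\CC[\h]$-module. Most irreducible representations,
however, are not unitary.

In this paper we show that the contravariant form of \emph{every} irreducible
lowest weight module polarizes a Hodge decomposition, and we use this to prove
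that the classical limit of category $\OO$ loses nothing.

To be precise, attach to every irreducible representation $\sigma$ of $W$ the
lowest eigenvalue $h_c(\sigma)$ of the Euler element on its Verma module. Say
that a copy of $\sigma$ in degree $a$ of a graded $W$-module has
\emph{height} $a-h_c(\sigma)$. Let $\WW_c$ be the category of graded
$R$-modules $M$, finitely generated over $\CC[\h]=S\h^*$, such that
$$
\Tor^{S\h^*}_\bullet(\CC,M)\text{ has heights }\le 0,\qquad
\Ext_{S\h}^\bullet(\CC,M)\text{ has heights }\ge 0 .
$$
Theorem \ref{main} states that
$$
\OO_c(W,\h)\simeq\WW_c ,
$$
and that the same inequalities, imposed on complexes, define the derived
category of $\OO_c(W,\h)$. It also states that the grading shifts of this
derived category form a semiorthogonal decomposition of the derived category
of all graded sheaves supported on $\h$. The group $W$ is arbitrary. As in
\cite{ES}, we assume $c(s^{-1})=\overline{c(s)}$; for a Coxeter group this
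means that $c$ is real. Other parameters are not treated here.

Thus the categories $\OO$ for all such $c$ sit inside one category of
commutative algebra, which does not depend on $c$. The unitary representations
are the irreducible objects on which $\h$ acts by zero (Theorem \ref{unit}).
Verma and dual Verma modules are given by the sheaves of the irreducible
modules at neighboring parameters (Proposition \ref{verma}). In type A, we
obtain fully faithful embeddings of the blocks of category $\OO$ into the
equivariant derived category of the Hilbert scheme (Corollary \ref{hilb}).

Let us describe the closest earlier work. Gordon and Stafford \cite{GS}
attached sheaves on the Hilbert scheme to filtered modules in type A, and Ma
\cite{Ma} studied these sheaves for finite dimensional modules using Hodge
filtrations. Bezrukavnikov and Okounkov conjectured that suitably filtered
Verma modules give the $K$-theoretic stable basis (see \cite{GN}). Our
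inequalities are an orbifold analog of the window conditions for stable
envelopes and their categorical lifts (\cite{Ok}, Section 4.1). Recently
Griffeth \cite{Gr1,Gr2} obtained a non-abelian Hodge theorem for \emph{finite
dimensional} representations of symplectic reflection algebras. The commuting
operators in Subsection \ref{kah} are given by the rotation formulas of
\cite{Gr1}. There the metric comes from the Kempf--Ness theorem and a trace
identity, which require finite dimension. We construct it instead one degree
at a time, by a step modeled on reflection functors for quivers \cite{Na}.
The resulting sign rule is a counterpart of the conjecture of Schmid and
Vilonen for real groups \cite{SV}. The passage from a
$\partial\bar\partial$-lemma to an equivalence of categories follows
\cite{DGMS} and Simpson \cite{Si}.

The paper is arranged as follows. Section 2 fixes notation. In Section 3 we
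construct the Hodge decomposition, and in Section 4 we use it to compare
extensions over $H_c$ and over $R$. The main theorem is proved in Section 5.
Section 6 contains applications and examples.

\section{Preliminaries}

\subsection{Rational Cherednik algebras}

Let $\h$ be a finite dimensional Hermitian vector space with an orthonormal
basis $y_i$, and let $x_i$ be the dual basis of $\h^*$. Let $W\subset U(\h)$
be a finite group and $S$ its set of reflections. For $s\in S$, let
$\alpha_s\in\h^*$ and $\alpha_s^\vee\in\h$ be eigenvectors of $s$ with
eigenvalues $\lambda_s\neq 1$ and $\lambda_s^{-1}$, such that
$(\alpha_s,\alpha_s^\vee)=2$. Throughout the paper, $c:S\to\CC$ is a
conjugation invariant function which is \emph{Hermitian}, that is,
$c_{s^{-1}}=\overline{c_s}$.

The algebra $H=H_c(W,\h)$ is the quotient of $\CC W\ltimes T(\h\oplus\h^*)$
by the relations
$$
[x_i,x_j]=[y_i,y_j]=0,\qquad
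[y_i,x_j]=\delta_{ij}-\sum_{s\in S}c_s(y_i,\alpha_s)(x_j,\alpha_s^\vee)s .
$$
Replacing the last right hand side by $0$ gives the algebra $R$. By the PBW
theorem \cite{EG}, $R$ is the associated graded algebra of $H$. Both algebras
are graded by $\deg x_i=1$, $\deg y_i=-1$, $\deg W=0$. On $H$ this grading is
given by the commutator with
$$
\mathbf h=\sum_ix_iy_i+z,\qquad
z=\frac{\dim\h}2-\sum_{s\in S}\frac{2c_s}{1-\lambda_s}s .
$$
The element $z$ is central and self-adjoint in $\CC W$, so it acts on an
irreducible representation $\sigma$ by a real number $h_c(\sigma)$.

\subsection{Category $\OO$ and the contravariant form}

A graded module will always be graded by $\RR$, and morphisms will have degree
zero. Call a graded module over $H$ or $R$ \emph{admissible} if it is finitely
generated over $S\h^*$. Its graded components are then finite dimensional, and
its degrees lie in finitely many sets $a+\ZZ_{\ge0}$. Every graded module is
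the direct sum of its parts with degrees in the various cosets of $\ZZ$.
Admissible $R$-modules with degrees in one coset are the same as
$W\times\CC^*$-equivariant coherent sheaves on $\h\oplus\h^*$ which are
set-theoretically supported on $\h$.

The category $\OO_c=\OO_c(W,\h)$ consists of the $H$-modules finitely
generated over $S\h^*$ on which $\h$ is locally nilpotent. We grade them by
the generalized eigenvalues of $\mathbf h$, which makes them admissible. By
\cite{GGOR}, Theorem 2.19, $\OO_c$ is a highest weight category. Its standard
objects are the Verma modules $M_c(\tau)=S\h^*\otimes\tau$. Its costandard
objects are the dual Verma modules $M_c(\tau)^\vee$, which are cofree on
$\tau$ as graded $S\h$-modules. Its simple objects are denoted by $L_c(\tau)$.
In all three modules the lowest component is $\tau$, in degree $h_c(\tau)$.

By \cite{ES}, Section 2, the module $L_c(\tau)$ has a nondegenerate
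$W$-invariant Hermitian form $\beta$, positive on $\tau$, such that
$\beta(y_iv,v')=\beta(v,x_iv')$. Distinct degrees are orthogonal. The module
is \emph{unitary} if $\beta$ is positive definite.

\subsection{The Koszul complex and the window}

For a graded module $M$ over $H$ or $R$, let $K(M)=\Lambda\h^*\otimes M$, with
the diagonal action of $W$ and the total grading. Let $\epsilon_i$ be exterior
multiplication by $x_i$, and $\iota_i$ the contraction with $y_i$. The
operators
$$
\partial=\sum_i\iota_i\otimes x_i,\qquad d=\sum_i\epsilon_i\otimes y_i
$$
have square zero, commute with $W$, and preserve the grading. Put
\begin{align*}
H_x(M)&=H(K(M),\partial)=\Tor_\bullet^{S\h^*}(\CC,M),\\
H_y(M)&=H(K(M),d)=\Ext^\bullet_{S\h}(\CC,M).
\end{align*}
For a bounded complex $M$ we use the total complexes. If the terms of $M$ are
admissible, then $H_x(M)$ is finite dimensional.

\begin{definition}
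In a graded $W$-module, the $\sigma$-isotypic component of degree $a$ has
\emph{height} $a-h_c(\sigma)$. We write $\mu$ for the operator of
multiplication by the height.
\end{definition}

Let $\DD$ be the full subcategory of the derived category of graded
$R$-modules whose objects are isomorphic to bounded complexes of admissible
modules. By the Artin--Rees lemma, these are all the bounded complexes with
admissible cohomology, so $\DD$ is triangulated.

\begin{definition}
The \emph{window} $\DD_c\subset\DD$ is the full subcategory of objects $M$
such that all heights in $H_x(M)$ are $\le0$ and all heights in $H_y(M)$ are
$\ge0$. The category $\WW_c$ consists of the admissible $R$-modules which lie
in $\DD_c$.
\end{definition}

It is clear that $\DD_c$ is triangulated. We write $\{A,B\}=AB+BA$. The next
lemma is the known formula for the square of the Dirac operator (see
\cite{Ci,HW}); we include the computation to fix the normalization.

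\begin{lemma}\label{dirac}
On $K(L_c(\tau))$ we have $\{\partial,d\}=\mu$. Also, $d$ is adjoint to
$\partial$ for the product of $\beta$ and the standard form on $\Lambda\h^*$.
\end{lemma}

\begin{proof}
We have
$\{\partial,d\}=1\otimes\sum_ix_iy_i+\sum_{i,j}\epsilon_i\iota_j\otimes[y_i,x_j]$.
On $\Lambda\h^*$, the operator $\sum_i\epsilon_i\iota_i$ is the degree, and
$$
\sum_{i,j}(y_i,\alpha_s)(x_j,\alpha_s^\vee)\epsilon_i\iota_j
=\frac{2(1-s)}{1-\lambda_s}.
$$
So $\{\partial,d\}$ equals $1\otimes\mathbf h+\deg\otimes1$ minus the diagonal
action of $z$, which is $\mu$. The second statement holds because $\epsilon_i$
is adjoint to $\iota_i$.
\end{proof}

\section{Hodge decomposition of irreducible modules}

\subsection{The sign rule}

\begin{theorem}\label{hodge}
The module $L=L_c(\tau)$ has a $\beta$-orthogonal decomposition
$L=\bigoplus_{p\ge0}L^p$ into graded $W$-submodules, with $\tau\subset L^0$,
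such that

(i) $(-1)^p\beta$ is positive definite on $L^p$;

(ii) $\h^*L^p\subset L^p\oplus L^{p+1}$ and $\h L^p\subset L^{p-1}\oplus L^p$.
\end{theorem}

We call $p$ the \emph{Hodge degree}. We denote by $\la\,,\ra$ the positive form
which equals $(-1)^p\beta$ on $L^p$, and by a star the adjoint for this form.

\begin{proof}
The lowest component $\tau$ is placed in $L^0$. Let $a>h_c(\tau)$, and suppose
that the decomposition has been constructed in degrees less than $a$, with (ii)
holding for the operators between these degrees. Fix an irreducible $\sigma$,
and let $K^j$ be the $\sigma$-isotypic part of $\Lambda^j\h^*\otimes L_{a-j}$.
On these spaces $\mu$ is a real number. We have to decompose $K^0$.

The spaces $K^1$ and $K^2$ already have Hodge gradings and positive forms. The
map $\partial:K^2\to K^1$ is $P+Q$, where $P$ and $Q$ have Hodge degrees $0$
and $1$. By Lemma \ref{dirac}, the map $d:K^1\to K^2$ is $P^*-Q^*$, and
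$d\partial d=\mu d$. The part of Hodge degree $1$ of this equation is
\begin{equation}\label{pqp}
P^*QP^*=0 .
\end{equation}

Let $X$ denote the surjection $\partial:K^1\to K^0$, and let $B=dX$, an
operator on $K^1$. Then
\begin{equation}\label{XB}
\beta(Xu,Xv)=\beta(Bu,v),\qquad XB=\mu X,\qquad B^2=\mu B .
\end{equation}
Since $\beta$ is nondegenerate on $K^0$, we have $\Ker X=\Ker B$. Also
$B=\mu-(P+Q)(P^*-Q^*)=B_0+B_1-B_1^*$, where
$$
B_0=\mu-PP^*+QQ^*,\qquad B_1=-QP^* .
$$
Separating Hodge degrees in $B^2=\mu B$, we get
\begin{equation}\label{B}
B_1^2=0,\quad B_0B_1=B_1(\mu-B_0),\quad B_0(B_0-\mu)=\{B_1,B_1^*\}.
\end{equation}
So we have a decomposition
$$
K^1=U_+\oplus U_-\oplus U_0,
$$
where $U_+=\im B_1$, $U_-=\im B_1^*$ and $U_0=\Ker B_1\cap\Ker B_1^*$. The
summands are graded by Hodge degree, stable under $W$ and $B_0$, and orthogonal
for both forms. We consider them in turn.

Let $0\ne u\in U_+$. By (\ref{pqp}), $P^*u=0$. As $u\in\im Q$, we have
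$Q^*u\ne0$. Hence $\la(B_0-\mu)u,u\ra=\la Q^*u,Q^*u\ra>0$. By (\ref{B}), the
operator $B_0(B_0-\mu)$ is also positive definite on $U_+$. It follows that
$B_0$ is positive definite on $U_+$. For $u,v\in U_+$, (\ref{XB}) gives
$\beta(Xu,Xv)=\beta(B_0u,v)$. So the spaces $X(U_+^p)$ are mutually orthogonal,
and $\beta$ is definite of sign $(-1)^p$ on $X(U_+^p)$.

For $u\in U_+$, the equation $XBu=\mu Xu$ reads $XB_1^*u=X(B_0-\mu)u$. Since
$U_-^p=B_1^*U_+^{p+1}$, we get $X(U_-^p)\subset X(U_+^{p+1})$.

On $U_0$ we have $B=B_0$ and $B_0^2=\mu B_0$. If $\mu=0$, then $X(U_0)=0$. If
$\mu\ne0$, then $B|_{U_0}$ is $\mu$ times an orthogonal projection of Hodge
degree zero. So the spaces $X(U_0^p)$ are orthogonal to each other and to
$X(U_+)$, and $\beta$ is definite of sign $(-1)^p\operatorname{sign}\mu$ on
$X(U_0^p)$.

Now define the part of $K^0$ of Hodge degree $p$ to be
$$
X(U_+^p)\oplus X(U_0^p)\ \text{ if }\mu\ge0,\qquad
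X(U_+^p)\oplus X(U_0^{p-1})\ \text{ if }\mu<0 .
$$
This is an orthogonal decomposition of $K^0$ satisfying (i), and $X$ has
components of Hodge degrees $0$ and $1$ only. Doing this for all $\sigma$, we
obtain the first inclusion of (ii) for $L_{a-1}\to L_a$. The second one follows
by taking $\beta$-adjoints.
\end{proof}

\subsection{K\"ahler identities and the classical limit}\label{kah}

Write the operators on $L$ as
$$
x_i=x_i'+x_i'',\qquad y_i=y_i'+y_i'',
$$
where $x_i',x_i''$ have Hodge degrees $0,1$, and $y_i',y_i''$ have Hodge
degrees $-1,0$. Then $y_i''=(x_i')^*$ and $y_i'=-(x_i'')^*$. The parts of lowest
Hodge degree in the relations of $H$ say that all the $x_i',y_j'$ commute. The
parts of highest Hodge degree say the same about $x_i'',y_j''$. Thus $L$ has
two structures of a graded $R$-module.

\begin{definition}
We denote by $\gr L$ the space $L$ with $R$ acting through $x_i',y_i'$.
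\end{definition}

Split the Koszul differentials accordingly, as $\partial=\partial'+\partial''$
and $d=d'+d''$. Let $\Delta'=\{\partial',\partial'^*\}$ and
$\Delta''=\{\partial'',\partial''^*\}$. Separating Hodge degrees in Lemma
\ref{dirac}, we find
\begin{equation}\label{kahler}
\begin{gathered}
d''=\partial'^*,\qquad d'=-\partial''^*,\\
\{\partial',d'\}=\{\partial'',d''\}=0,\qquad\Delta'-\Delta''=\mu .
\end{gathered}
\end{equation}

\begin{proposition}\label{inwin}
The module $\gr L$ belongs to $\WW_c$. It has the same graded character and the
same support in $\h$ as $L$.
\end{proposition}

\begin{proof}
Both Laplacians are nonnegative. So by (\ref{kahler}), $\Delta'$ is invertible
in positive heights, and $\Delta''=\{d',d'^*\}$ is invertible in negative
heights. Hence $\partial'$ is exact in positive heights and $d'$ is exact in
negative heights. In particular $L/\sum x_i'L$ is finite dimensional, so
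$\gr L$ is admissible, and $L^p=0$ for large $p$. As an $S\h^*$-module, $\gr L$
is the associated graded of the finite filtration of $L$ by the
$S\h^*$-submodules $L^{\ge p}$. So the supports agree.
\end{proof}

\section{Comparison of extensions}

\subsection{A complex computing Ext}

Let $A$ be $H$ or $R$. Let $V=\h^*\oplus\h$, and let $\xi_i,\eta_i\in V^*$ be
the basis dual to $x_i,y_i$, so $\deg\xi_i=-1$ and $\deg\eta_i=1$. For graded
$A$-modules $M,N$, let $\EE(M,N)$ be the space of $W$-invariant elements of
degree zero in $\Lambda V^*\otimes\Hom_\CC(M,N)$. The cohomological degree is
the exterior degree, and there is an obvious composition. Let $D$ be the
supercommutator with $\Theta=\sum_i(\xi_i\otimes x_i+\eta_i\otimes y_i)$:
$$
D(\phi\otimes f)=\sum_i\xi_i\phi\otimes(x_if-fx_i)
+\sum_i\eta_i\phi\otimes(y_if-fy_i).
$$

\begin{lemma}\label{model}
We have $D^2=0$, and $\EE(M,N)$ computes $\Ext^\bullet(M,N)$ in graded
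$A$-modules. The dg algebra $\EE(M,M)$ is quasi-isomorphic to the endomorphism
algebra of a projective resolution of $M$.
\end{lemma}

\begin{proof}
We use the Koszul resolution (cf.\ \cite{EG}). Let $\Lambda V^*$ act on
$\Lambda V$ by contractions, and put
$P(M)=A\otimes_{\CC W}(\Lambda V\otimes M)$. Define
$$
\delta(a\otimes u)=\sum_i(ax_i\otimes\xi_iu+ay_i\otimes\eta_iu).
$$
This operator supercommutes with $1\otimes f$ for every $f\in\EE(M,N)$.

By the defining relations, $\Theta^2=\sum_{w\in S\cup\{1\}}\kappa_w\otimes w$
with $\kappa_w\in\Lambda^2V^*$, and
$\delta^2(a\otimes u)=-\sum aw\otimes\kappa_wu$. For $s\in S$, the form
$\kappa_s$ is a multiple of the product of the two coordinates not fixed by
$s$. So contraction with $\kappa_w$ takes values in $\Lambda(V^w)$, whence
$\delta^2=-1\otimes\Theta^2$. Thus $1\otimes\Theta-\delta$ is a differential on
$P(M)$. Its associated graded for the PBW filtration is the Koszul complex of
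$SV$ tensored with $M$. So $P(M)$ is a projective resolution of $M$.

The map $f\mapsto1\otimes f$ is injective and multiplicative, and it turns $D$
into the supercommutator with the differential. Composing it with the
augmentation $P(N)\to N$, we get an isomorphism $\EE(M,N)\to\Hom_A(P(M),N)$.
All the statements follow.
\end{proof}

\subsection{The level filtration}

Let $M,N$ be admissible. Consider a term $\xi_I\eta_J\otimes f$ of degree zero,
with $f:M_m\to N_{m'}$. We define its \emph{level} to be $a=m+|I|=m'+|J|$. The
$\eta_J$ span a copy of $\Lambda\h^*$ and the $\xi_I$ span its dual, so
$$
\EE(M,N)=\prod_a\EE_a,\qquad \EE_a=\bigl(K(M)_a^*\otimes K(N)_a\bigr)^W .
$$
The level of a product is at least the level of each factor. We have
$D=D_0+D_1$, where
\begin{align*}
D_0(\phi\otimes f)&=\sum_i(\eta_i\phi\otimes y_if-\xi_i\phi\otimes fx_i),\\
D_1(\phi\otimes f)&=\sum_i(\xi_i\phi\otimes x_if-\eta_i\phi\otimes fy_i).
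\end{align*}
Here $D_0$ preserves the level, and $D_1$ raises it by one. If $t$ denotes the
transpose and $\varsigma=(-1)^{|I|}$, then on $\EE_a$
\begin{equation}\label{D0}
D_0=-\partial^t\otimes1+\varsigma\otimes d .
\end{equation}
For bounded complexes $M,N$ we take the total complex and include their
differentials in $D_0$. It computes
$\Hom^\bullet(M,N)=\bigoplus_j\Hom(M,N[j])$ in the derived category.

\begin{lemma}\label{level}
Let $M,N$ be bounded complexes of admissible $A$-modules, and let
$G_a=\Hom_W(H_x(M)_a,H_y(N)_a)$.

(i) If $G_a=0$ for all $a>b$, then $\EE_{>b}=\prod_{a>b}\EE_a$ is acyclic. In
particular, $\Hom^\bullet(M,N)$ is finite dimensional.

(ii) If $G_a=0$ for all $a\ne a_0$, then $\Hom^\bullet(M,N)\cong G_{a_0}$.
\end{lemma}

\begin{proof}
By (\ref{D0}) and the K\"unneth formula, $H(\EE_a,D_0)=G_a$. The levels form a
discrete set bounded below. So in (i), a primitive of a cocycle can be
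constructed one level at a time. A suitable $b$ exists because $H_x(M)$ is
finite dimensional. Part (ii) follows from (i), since $\EE/\EE_{>a_0}$ has a
finite filtration in which all quotients but one are acyclic.
\end{proof}

\begin{corollary}\label{full}
The functor from $D^b(\OO_c)$ to the derived category of graded $H$-modules is
fully faithful.
\end{corollary}

\begin{proof}
We have $H_x(M_c(\tau))=\tau$ and $H_y(M_c(\sigma)^\vee)=\sigma$. By Lemma
\ref{level}, $\Hom^\bullet(M_c(\tau),M_c(\sigma)^\vee)$ is $\CC$ in degree zero
if $\sigma=\tau$, and vanishes otherwise. The same is true in the highest weight
category $\OO_c$, and each of the two families generates $D^b(\OO_c)$.
\end{proof}

\subsection{The $\partial\bar\partial$-lemma}

From now on in this section, $L=\bigoplus_\tau L_c(\tau)$ and $\EE=\EE(L,L)$. We
have $D=D'+D''$, where $D'$ and $D''$ are the differentials given by the two
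$R$-module structures of Subsection \ref{kah}. All three have square zero, so
$D'$ and $D''$ anticommute. Note that $(\EE,D')=\EE(\gr L,\gr L)$.

Let $b=\max_\sigma h_c(\sigma)$. Then $\bar\EE=\EE/\EE_{>b}$ is a finite
dimensional algebra. All heights in degrees $>b$ are positive. So by Lemma
\ref{dirac}, Proposition \ref{inwin} and Lemma \ref{level}, the projection
$\EE\to\bar\EE$ is a quasi-isomorphism for both $D$ and $D'$.

\begin{theorem}\label{ddbar}
As a graded module over the exterior algebra on $D'$ and $D''$, the space
$\bar\EE$ is a direct sum $E\oplus F$, where $F$ is free and $D'=D''=0$ on $E$.
\end{theorem}

\begin{proof}
We first study the level-preserving parts $D_0'$ and $D_0''$. Define
$$
I'(\phi\otimes f)=\sum_i\Bigl(\frac{\partial\phi}{\partial\eta_i}\otimes x_i'f
+\frac{\partial\phi}{\partial\xi_i}\otimes fy_i'\Bigr),
$$
and define $I''$ in the same way using $x_i'',y_i''$. These operators preserve
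the level, and on $\EE_a$ we have $I'=d'^t\otimes1+\varsigma\otimes\partial'$
and $I''=d''^t\otimes1+\varsigma\otimes\partial''$. Give
$\bar\EE=\bigoplus_{a\le b}\EE_a$ the positive form induced by $\la\,,\ra$. By
(\ref{kahler}) and (\ref{D0}),
$$
D_0''^*=I',\qquad D_0'^*=-I'',\qquad\{D_0',D_0''^*\}=0,
$$
$$
\{D_0',D_0'^*\}=\Delta'^t\otimes1+1\otimes\Delta'',\qquad
\{D_0'',D_0''^*\}=\Delta''^t\otimes1+1\otimes\Delta' .
$$
The last two operators differ by $\mu^t\otimes1-1\otimes\mu$, which vanishes on
$W$-invariants. So they are equal; call this operator $\Box$.

The four operators $D_0',D_0'',D_0'^*,D_0''^*$ vanish on $\Ker\Box$. On any
other eigenspace of $\Box$ they satisfy the relations of a nondegenerate
Clifford algebra. Its irreducible module has dimension $4$, and $D_0'D_0''$ has
rank $1$ on it. Hence $\rk\Box=4r$, where $r=\rk(D_0'D_0'')$. Since $D'D''$ is
block triangular with diagonal part $D_0'D_0''$,
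\begin{equation}\label{lower}
\rk(D'D'')\ge r .
\end{equation}

Next we bound the ranks of $D'$ and $D''$ from above. This step imitates the
localization inequality in equivariant cohomology. Let $\omega$ be
multiplication by $\sum_i\xi_i\eta_i$. It raises the level, so it acts on
$\bar\EE$, and it commutes with $D_0'$ and $D_1'$. Since
$[\omega,\partial/\partial\eta_i]=\xi_i$ and
$[\omega,\partial/\partial\xi_i]=-\eta_i$, we have $[\omega,I']=D_1'$. Therefore
$$
e^\omega(D_0'+I')e^{-\omega}=D'+I' .
$$
The operator $D_0'+I'=D_0'+D_0''^*$ has square zero, kills $\Ker\Box$, and
preserves its orthogonal complement. So its rank is at most $2r$.

Now $D'$ and $I'$ have cohomological degrees $1$ and $-1$. So $D'+I'$ is
conjugate to $v(D'+v^{-2}I')$ for every $v\ne0$. Letting $v\to\infty$, we get
$\rk D'\le\rk(D'+I')$. The same argument applies to $D''$, with
$D_0''+I''=D_0''-D_0'^*$. Thus
\begin{equation}\label{upper}
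\rk D'\le2r,\qquad\rk D''\le2r .
\end{equation}

By (\ref{lower}), there are $r$ homogeneous elements of $\bar\EE$ whose images
under $D'D''$ are linearly independent. They generate a free submodule $F$ of
dimension $4r$. An exterior algebra is self-injective, so $F$ has a graded
complement $E$. Each of $D',D''$ has rank $2r$ on $F$, so by (\ref{upper}) both
vanish on $E$.
\end{proof}

\begin{corollary}\label{functor}
There is a fully faithful triangulated functor $\Phi_c:D^b(\OO_c)\to\DD_c$ such
that $\Phi_c(L_c(\tau))=\gr L_c(\tau)$ for all $\tau$.
\end{corollary}

\begin{proof}
Let $Z=\Ker D''=E\oplus D''F$. This is a subalgebra of $\bar\EE$ on which
$D=D'$. The complexes $(F,D)$, $(F,D')$ and $(D''F,D')$ are acyclic. So all the
maps
$$
(\EE,D)\to(\bar\EE,D)\leftarrow(Z,D')\to(\bar\EE,D')\leftarrow(\EE,D')
$$
are quasi-isomorphisms of dg algebras. They match the projections onto the
summands $L_c(\tau)$.

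The thick subcategory generated by an object of a derived category of modules
is equivalent to the category of perfect modules over its dg endomorphism
algebra, and the latter is invariant under quasi-isomorphisms \cite{Ke}. So by
Lemma \ref{model}, the thick subcategories generated by $L$ and by $\gr L$ are
equivalent, with $L_c(\tau)\mapsto\gr L_c(\tau)$. The first of them is
$D^b(\OO_c)$, by Corollary \ref{full} and because $D^b(\OO_c)$ is idempotent
complete. Every object of $D^b(\OO_c)$ is obtained from the $L_c(\tau)$ by
shifts and cones, so the image lies in $\DD_c$ by Proposition \ref{inwin}.
\end{proof}

\section{The equivalence}

\subsection{The main theorem}

For $r\in\RR$, let $\DD_c^r$ be obtained from $\DD_c$ by raising all degrees by
$r$. Thus $M\in\DD_c^r$ if the heights in $H_x(M)$ are $\le r$ and those in
$H_y(M)$ are $\ge r$.

\begin{theorem}\label{main}
Let $W\subset U(\h)$ be a finite group, and $c$ a Hermitian parameter.

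(i) The functor $\Phi_c$ is an equivalence $D^b(\OO_c)\simeq\DD_c$.

(ii) It restricts to an equivalence $\OO_c\simeq\WW_c$, which is exact as a
functor to graded $R$-modules. This equivalence preserves graded $W$-characters
and supports in $\h$, and for all $j$
$$
\Ext^j_{\OO_c}(M,N)=\Ext^j_R(\Phi_cM,\Phi_cN),
$$
where the right hand side is taken in graded $R$-modules.

(iii) The categories $\DD_c^r$, $r\in\RR$, form a semiorthogonal decomposition
of $\DD$. That is, $\Hom^\bullet(\DD_c^r,\DD_c^{r'})=0$ for $r<r'$, and every
object of $\DD$ is a finite iterated extension of objects of these categories.
\end{theorem}

\begin{remark}
It follows that $\WW_c$ is closed under kernels and cokernels, that it has
exactly one simple object for each irreducible representation of $W$, and that
a complex lies in the window if and only if all its cohomology modules do. These
statements do not mention the Cherednik algebra, and they are not visible from
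the definition of the window.
\end{remark}

\subsection{Proof of the main theorem}

For $M\in\DD$, let $u(M)$ be the largest height in $H_x(M)$ and $l(M)$ the
smallest height in $H_y(M)$. For zero spaces we use $-\infty$ and $+\infty$,
respectively. Let $\TT^r\subset\DD_c^r$ be the essential image of $\Phi_c$, with
all degrees raised by $r$.

\begin{lemma}\label{detect}
(i) If $u(M)<l(N)$, then $\Hom^\bullet(M,N)=0$. In particular, $l(M)\le u(M)$
for $M\ne0$.

(ii) If $u(M)=r\in\RR$, then $\Hom^\bullet(M,N)\ne0$ for some $N\in\TT^r$.
\end{lemma}

\begin{proof}
(i) All the spaces $G_a$ of Lemma \ref{level} vanish.

(ii) We may assume $r=0$. Among the representations which occur in $H_x(M)$ at
height $0$, choose $\sigma$ with the largest $h_c(\sigma)$, and let
$N=\gr L_c(\sigma)$. A common constituent of $H_x(M)_a$ and $H_y(N)_a$ must have
height $0$, so $G_a=0$ for $a>h_c(\sigma)$. The complex $K(N)$ vanishes in
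degrees below $h_c(\sigma)$, and equals $\sigma$ in degree $h_c(\sigma)$. So
$G_a\neq0$ for exactly one $a$, and Lemma \ref{level}(ii) applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Semiorthogonality is Lemma \ref{detect}(i). For the rest of (i) and (iii), we
may fix a coset of $\ZZ$ in $\RR$ and work only with objects whose degrees lie
in it. Then all heights lie in a finite union of cosets of $\ZZ$.

Let $M\in\DD$ be nonzero, and $r=u(M)$. The category $\TT^r$ is generated by an
exceptional collection, the images of the Verma modules. All $\Hom^\bullet$
spaces in $\DD$ are finite dimensional by Lemma \ref{level}. So by \cite{Bo}
there is an exact triangle
$$
M'\to M\to N\to M'[1],\qquad N\in\TT^r,\quad\Hom^\bullet(M',\TT^r)=0 .
$$
Since $l(M)\le r$, the long exact sequences give $u(M')\le r$ and
$l(M')\ge l(M)$. By Lemma \ref{detect}(ii), in fact $u(M')<r$.

Repeat this step with $M'$ in place of $M$. The number $u$ strictly decreases
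within a discrete set, while $l$ does not decrease. By Lemma \ref{detect}(i), we
reach the zero object after finitely many steps. This proves (iii). If
$M\in\DD_c$ is nonzero, then $u(M)=l(M)=0$. So $M'=0$ already at the first step,
and $M\in\TT^0$. This proves (i).

Finally, $\Phi_c$ takes simple objects to nonzero modules. By induction on the
length, it takes all of $\OO_c$ to modules, and short exact sequences to short
exact sequences. Hence $H^j(\Phi_cX)=\Phi_c(H^jX)$ for $X\in D^b(\OO_c)$. So
$\Phi_cX$ is a module if and only if $X\in\OO_c$, and (i) gives
$\OO_c\simeq\WW_c$. The statements on characters and supports follow from
Proposition \ref{inwin} by exactness, and the one on Ext groups follows from (i).
\end{proof}

\section{Applications}

\subsection{Dependence on the parameter}

For complex reflection groups, equivalences between categories $\OO$ at
different parameters have been constructed using the KZ functor (see \cite{Ro}).
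In the following situation the two categories become literally the same.

\begin{corollary}\label{facet}
Suppose that for all $\sigma,\tau$ and all $m\in\ZZ$, the numbers
$h_c(\sigma)-h_c(\tau)-m$ and $h_{c'}(\sigma)-h_{c'}(\tau)-m$ have the same sign
(positive, negative or zero). Then $\OO_c\simeq\OO_{c'}$ with
$L_c(\tau)\mapsto L_{c'}(\tau)$, and $\gr L_c(\tau)\cong\gr L_{c'}(\tau)$ up to a
shift of the grading.
\end{corollary}

\begin{proof}
Take the part of $\WW_c$ with degrees in $h_c(\tau)+\ZZ$, and lower all degrees
by $h_c(\tau)$. The resulting category is defined by the same conditions for $c$
and for $c'$. Its simple objects are distinguished by their lowest components.
\end{proof}

Next we identify the standard and costandard objects of $\WW_c$.

\begin{proposition}\label{verma}
For sufficiently small $\varepsilon>0$, up to a shift of the grading,
$$
\Phi_c(M_c(\tau))\cong\gr L_{(1-\varepsilon)c}(\tau),\qquad
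\Phi_c(M_c(\tau)^\vee)\cong\gr L_{(1+\varepsilon)c}(\tau).
$$
\end{proposition}

\begin{proof}
Let $N=\gr L_{(1-\varepsilon)c}(\tau)$, regraded to start in degree $h_c(\tau)$.
Consider a copy of $\sigma$ in $K(N)$ which lies $m$ degrees above the lowest
one, and put $g=h_c(\sigma)-h_c(\tau)$. Its height for $c$ is $m-g$, and its
original height was $m-g+\varepsilon g$. For small $\varepsilon$ these have the
same sign whenever $m\ne g$, and the original height is positive when $m=g>0$.
By Proposition \ref{inwin}, $N\in\WW_c$, and the part of $H_x(N)$ of height $0$
is just the lowest component $\tau$.

Write $N=\Phi_cX$. Let $\OO'\subset\OO_c$ be the Serre subcategory of modules
with no degrees below $h_c(\tau)$. Then $X\in\OO'$. For $Y\in\OO'$, Lemma
\ref{level}(ii) gives
$$
\Ext^\bullet(X,Y)\cong\Hom_W(\tau,(\Phi_cY)_{h_c(\tau)}),
$$
concentrated in cohomological degree zero. So $X$ is the projective cover of
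$L_c(\tau)$ in $\OO'$, which is $M_c(\tau)$.

For $(1+\varepsilon)c$, the same computation shows that the part of $H_y$ of
height $0$ is $\tau$. So we get the injective hull of $L_c(\tau)$ in $\OO'$,
which is $M_c(\tau)^\vee$.
\end{proof}

Thus, as the parameter moves away from $0$ along a ray, a single sheaf plays
three roles. It is a dual Verma module on one wall
$h_c(\sigma)-h_c(\sigma')\in\ZZ_{>0}$, an irreducible module until the next wall,
and a Verma module on that next wall.

\subsection{Unitary representations}

Let $Q_c(\tau)$ be the quotient of the graded $\CC W\ltimes S\h^*$-module
$M_c(\tau)=S\h^*\otimes\tau$ by the submodule $J$ generated by all components of
height $0$ other than the lowest one. We regard it as an $R$-module on which
$\h$ acts by zero.

\begin{theorem}\label{unit}
The following conditions are equivalent:

(i) $L_c(\tau)$ is unitary;

(ii) $\h$ acts by zero on $\Phi_c(L_c(\tau))$, i.e., this sheaf is
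scheme-theoretically supported on the zero section of $T^*\h$;

(iii) $Q_c(\tau)$ has no components of negative height.

\noindent In this case $\Phi_c(L_c(\tau))=Q_c(\tau)$.
\end{theorem}

\begin{proof}
Let $L=L_c(\tau)$. By Theorem \ref{hodge}, (i) means that $L=L^0$. Since
$\tau\subset L^0$ generates $L$ over $S\h^*$, this holds if and only if all
$x_i''$ vanish. As $y_i'=-(x_i'')^*$, this is (ii).

To compare (i) and (iii), we argue as one does for highest weight modules of
Hermitian Lie groups \cite{EHW}. Write $L=(S\h^*\otimes\tau)/J_c$. Let
$a>h_c(\tau)$, and suppose that $\beta$ is positive and $J_c=J$ in all degrees
below $a$. For a nonzero isotypic vector $v\in L_a$ of height $\mu$,
$$
\mu\,\beta(v,v)=\sum_i\beta(y_iv,y_iv)>0,
$$
because $L$ has no singular vectors in degree $a$. So $L_a$ has no components of
height $0$, and $\beta$ is positive on $L_a$ exactly when $L_a$ has no components
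of negative height.

By Lemma \ref{dirac}, $J_c/\h^*J_c=\Tor_1^{S\h^*}(\CC,L)$ lives in height $0$. So
in degree $a$ and nonzero heights, $J_c=\h^*J_c=\h^*J=J$. In height $0$, both
$J_c$ and $J$ are the whole component. Hence $L_a=Q_c(\tau)_a$. The remaining
statements follow by induction on $a$.
\end{proof}

Negative heights occur only in degrees below $\max_\sigma h_c(\sigma)$, so (iii)
is a finite test. Also, by Theorem \ref{main}, all Ext groups between unitary
representations are the Ext groups between the explicit sheaves $Q_c(\tau)$.

\subsection{The rank 1 case}

Let $W$ be cyclic and $\dim\h=1$. In the notation of \cite{ES}, Section 3, the
module $L_c(\CC)$ has a basis $v_k=x^kv_0$, and $yv_k=(k-b_k)v_{k-1}$ for certain
real numbers $b_k$. The Hodge degree of $v_k$ is the number of $j$ with
$1\le j\le k$ and $j<b_j$. In $\gr L_c(\CC)$, consecutive basis vectors $v_{k-1}$
and $v_k$ are joined by $x$ if $k>b_k$, and by $y$ if $k<b_k$.

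For $W=\ZZ/2$ we have $b_k=2c$ for odd $k$, and $b_k=0$ for even $k$. At $c=3/2$,
by Proposition \ref{verma}, the sequence
$0\to M_c(\CC_-)\to M_c(\CC)\to L_c(\CC)\to0$ becomes, up to twists and shifts,
$$
0\to\CC[x]\xrightarrow{\ x^2\ }\CC[x,y]/(xy,y^2)\to\CC[x,y]/(x,y)^2\to0 .
$$
In particular, the sheaf of a Verma module need not be the naive limit
$\CC[\h]\otimes\tau$.

\subsection{Type A}

Let $W=S_n$ and $\h=\CC^n$. Then $h_c(\sigma)=\frac n2-c\cdot{\rm ct}(\sigma)$,
so the window is given by inequalities between degrees and contents of Young
diagrams. Let $Y\subset{\rm Hilb}_n(\CC^2)$ be the locus of subschemes
set-theoretically supported on the line $y=0$. The McKay equivalence
\cite{BKR,Ha} between $D^b_{S_n}(\CC^{2n})$ and $D^b({\rm Hilb}_n(\CC^2))$ is
torus equivariant and linear over $\CC^{2n}/S_n$. So it identifies the integrally
graded part of $\DD$ with the category $\DD_Y$ of $\CC^*$-equivariant coherent
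complexes supported on $Y$.

For $r\in\RR$, let $\OO_c^r$ be the sum of the blocks of $\OO_c$ containing the
$L_c(\tau)$ with $h_c(\tau)+r\in\ZZ$. Theorem \ref{main} now gives the following.

\begin{corollary}\label{hilb}
For every real $c$, the category $\DD_Y$ has a semiorthogonal decomposition with
components $D^b(\OO_c^r)$, $r\in\RR$. In particular, the derived category of any
block of $\OO_c(S_n,\CC^n)$ embeds fully faithfully into the $\CC^*$-equivariant
derived category of ${\rm Hilb}_n(\CC^2)$.
\end{corollary}

For example, let $c=1/m$ with $2\le m\le n$. By \cite{ES}, Section 5, the simple
submodule of the polynomial representation is unitary, and it is the ideal of the
locus in $\CC^n$ where some $m$ coordinates coincide. By Theorem \ref{unit}, the
corresponding simple object of $\WW_c$ is this same ideal, placed on the zero
section.

\begin{thebibliography}{DGMS}

\bibitem[Bo]{Bo} A. Bondal, Representations of associative algebras and coherent
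sheaves, Math. USSR Izv. 34 (1990), 23--42.

\bibitem[BKR]{BKR} T. Bridgeland, A. King, M. Reid, The McKay correspondence as an
equivalence of derived categories, J. Amer. Math. Soc. 14 (2001), 535--554.

\bibitem[Ci]{Ci} D. Ciubotaru, Dirac cohomology for symplectic reflection algebras,
arXiv:1502.05671.

\bibitem[DGMS]{DGMS} P. Deligne, P. Griffiths, J. Morgan, D. Sullivan, Real homotopy
theory of K\"ahler manifolds, Invent. Math. 29 (1975), 245--274.

\bibitem[EHW]{EHW} T. Enright, R. Howe, N. Wallach, A classification of unitary
highest weight modules, Progr. Math. 40, Birkh\"auser, 1983, 97--143.

\bibitem[EG]{EG} P. Etingof, V. Ginzburg, Symplectic reflection algebras,
Calogero--Moser space, and deformed Harish-Chandra homomorphism, Invent. Math. 147
(2002), 243--348.

\bibitem[ES]{ES} P. Etingof, E. Stoica, Unitary representations of rational
Cherednik algebras (with an appendix by S. Griffeth), arXiv:0901.4595.

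\bibitem[GGOR]{GGOR} V. Ginzburg, N. Guay, E. Opdam, R. Rouquier, On the category
$\OO$ for rational Cherednik algebras, Invent. Math. 154 (2003), 617--651.

\bibitem[GS]{GS} I. Gordon, J. T. Stafford, Rational Cherednik algebras and Hilbert
schemes II: representations and sheaves, arXiv:math/0410293.

\bibitem[GN]{GN} E. Gorsky, A. Negu\c{t}, Infinitesimal change of stable basis,
arXiv:1510.07964.

\bibitem[Gr1]{Gr1} S. Griffeth, The $n!$ theorem via quaternionic rotation of
Cherednik algebras, arXiv:2611.27113.

\bibitem[Gr2]{Gr2} S. Griffeth, A non-abelian Hodge theorem for quaternionic
reflection groups, arXiv:2612.47313.

\bibitem[Ha]{Ha} M. Haiman, Vanishing theorems and character formulas for the
Hilbert scheme of points in the plane, Invent. Math. 149 (2002), 371--407.

\bibitem[HW]{HW} J.-S. Huang, K. D. Wong, A Casselman--Osborne theorem for rational
Cherednik algebras, arXiv:1511.07965.

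\bibitem[Ke]{Ke} B. Keller, Deriving DG categories, Ann. Sci. \'Ecole Norm. Sup. 27
(1994), 63--102.

\bibitem[Ma]{Ma} X. Ma, From Cherednik algebras to knot homology via cuspidal
D-modules, arXiv:2407.00971.

\bibitem[Na]{Na} H. Nakajima, Reflection functors for quiver varieties and Weyl group
actions, Math. Ann. 327 (2003), 671--721.

\bibitem[Ok]{Ok} A. Okounkov, Enumerative geometry and geometric representation
theory, arXiv:1701.00713.

\bibitem[Ro]{Ro} R. Rouquier, $q$-Schur algebras and complex reflection groups, I,
arXiv:math/0509252.

\bibitem[SV]{SV} W. Schmid, K. Vilonen, Hodge theory and unitary representations of
reductive Lie groups, arXiv:1206.5547.

\bibitem[Si]{Si} C. Simpson, Higgs bundles and local systems, Publ. Math. IH\'ES 75
(1992), 5--95.

\end{thebibliography}
\end{document}
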